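\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{rmk}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\gf}{\mathfrak{g}}
\newcommand{\hf}{\mathfrak{h}}
\newcommand{\tf}{\mathfrak{t}}
\newcommand{\lf}{\mathfrak{l}}
\newcommand{\mf}{\mathfrak{m}}
\newcommand{\af}{\mathfrak{a}}
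\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\disc}{\operatorname{disc}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\SP}{\operatorname{Sp}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title[Equidistribution and lattice counting]
{Equidistribution and lattice counting on reductive homogeneous spaces of maximal rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{22E40, 22F30, 11P21, 37A17}
\keywords{Homogeneous space, lattice counting, equidistribution, torus orbit, Hecke operator}

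\begin{document}

\begin{abstract}
Let $Z=G/H$ be a homogeneous space of a semisimple group defined over $\Q$, with $H$ reductive of maximal rank. We show that the translates of a closed $H$-orbit in an arithmetic quotient of $G$ equidistribute at a polynomial rate. This gives, for every $n$, a power saving in the count of integral $n\times n$ matrices with a given irreducible characteristic polynomial. The method also yields the equidistribution of the torus packets of primitive number fields of any degree under the generalized Riemann hypothesis, and unconditionally for fields of even degree $n\ge4$ with alternating Galois group.
\end{abstract}

\maketitle

\section{Introduction}

Lattice points on a homogeneous space $Z=G/H$ can be counted by following one closed orbit. Let $\Gamma$ be a lattice in $G$ such that $H\Gamma/\Gamma$ carries an invariant probability measure $\mu_H$. The number of points of $\Gamma H/H$ in a large ball of $Z$ is governed by the translates $g\mu_H$, and a rate for their convergence to the Haar measure gives an error term in the count. For symmetric spaces such a rate comes from the decay of matrix coefficients (\cite{DRS}, \cite{EM}, \cite{BO}). Kr\"otz, Sayag and Schlichtkrull \cite{KSS} proved decay estimates on spaces of spherical type in order to take the counting further. However, decay fails already for one of the examples in \cite{KSS} (see \ref{ex-sph}), and most reductive homogeneous spaces are far from spherical.

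We replace sphericity by a different assumption, namely that $H$ has {\it maximal rank}. This allows $H$ to be as small as a torus. We also assume that $G$ and $H$ are defined over $\Q$, that $G$ is $\Q$-simple without compact factors, and that $\Gamma$ is arithmetic. The first main result, Theorem \ref{thm-translates}, is the bound
\begin{equation}\label{T1}
\Big|\int f\,d(g\mu_H)-\int_{G/\Gamma} f\Big|\le C\,\|f\|_{C^s}\,\log(2+\|g\|)\,D_H(g)^{-\kappa}\qquad(g\in G).
\end{equation}
Here $\kappa>0$, and $D_H(g)$ is large exactly when $g$ is far from all proper rational subgroups containing $H$. Some such condition is necessary for equidistribution.

From (\ref{T1}) we derive a counting theorem for regular adjoint orbits, Theorem \ref{thm-count}. Its best known case is the following (Corollary \ref{cor-charpoly}). Let $\chi\in\Z[t]$ be monic and irreducible of degree $n\ge 2$. Then for any norm on $M_n(\R)$,
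\begin{equation}\label{T2}
\#\{x\in M_n(\Z)\mid \det(t-x)=\chi,\ |x|\le R\}
=c_\chi R^{\frac{n(n-1)}2}+O\big(R^{\frac{n(n-1)}2-\kappa}\big).
\end{equation}

The estimate behind (\ref{T1}) is uniform in the torus, so it also applies when $\chi$ varies. This is Linnik's problem. Our second main result, Theorem \ref{thm-packets}, is an equidistribution theorem for adelic orbits of maximal tori in any $\Q$-simple group, under a hypothesis on the splitting of small primes. For $\PGL_n$ it reads as follows (Corollary \ref{cor-packets}). Let $\cO$ be an order in a number field $k$ of degree $n$, and let $\mu$ be the measure on an associated packet of torus orbits in $X_n=\PGL_n(\R)/\PGL_n(\Z)$. Then for bounded Lipschitz functions $f$,
\begin{equation}\label{T3}
\Big|\int f\,d\mu-\int_{X_n}f\Big|\le C_f\exp\big(-\kappa\sqrt{\log|\disc\cO|}\,\big).
\end{equation}
This holds unconditionally if $n\ge4$ is even and the Galois group is $A_n$. Under the generalized Riemann hypothesis (GRH) it holds whenever $k$ has no intermediate subfields.

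Let us place these results among earlier ones. Eskin, Mozes and Shah \cite{EMS} proved the equidistribution of translates, and the main term in (\ref{T2}), by means of Ratner's theorems, which give no rate. Counting on wavefront spherical spaces is treated in \cite{KSS2}. For semisimple $H$ and congruence lattices there are the effective results of \cite{EMMV} and \cite{ELMW}, which rest on a spectral gap for $H$. A torus has none. For tori, Sarkar \cite{Sa} obtained rates for certain groups of rank at most two, and with them (\ref{T2}) for $n=3$, from the work of Lindenstrauss, Mohammadi, Wang and Yang \cite{LMWY} on unipotent flows. Packets equidistribute for $n=2$ by Duke \cite{Du}, and for $n=3$ by Einsiedler, Lindenstrauss, Michel and Venkatesh \cite{ELMV2}, whose method extends to prime $n$ if subconvexity is granted. For general $n$ there are lower bounds for the entropy of limit measures (\cite{ELMV1}, \cite{Kh}). We know of no earlier result of the form (\ref{T3}) for general $n$, even under GRH.

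The proofs use neither Ratner's theorems nor period formulas. They follow the outline of Linnik's ergodic method \cite{Li}, and the new point is a substitute in all ranks for his basic lemma. It states that the measure on an adelic torus orbit has nearly bounded density at a small scale (Theorem \ref{thm-density}). Such a measure is described by a set of integral points $x$ on an adjoint orbit. It is invariant under a Hecke step at $p$, whose direction is read off from $x$ modulo $p$. If the residues of $x$ are well spread, then the spectral gap of the Hecke operator bounds the density. If they are badly spread for most $p$, then many points $x$ lie on a hypersurface of low degree. This dichotomy is the inverse sieve of Helfgott--Venkatesh \cite{HV} and Walsh \cite{Wa}, which goes back to \cite{Ga} and \cite{BP}. We exclude the hypersurface by a second use of the invariance (Theorem \ref{thm-subvar}), in the spirit of the escape from subvarieties in \cite{EMO}. The last step, from a density bound to equidistribution by averaging, is familiar from \cite{Ve}, \cite{BG} and \cite{LMWY}.

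We make no attempt to optimize the exponents. The restrictions to maximal rank and to arithmetic lattices are essential to the method.

\section{Homogeneous spaces of maximal rank}

Algebraic groups over $\Q$ are denoted by bold letters, e.g.\ $\bH$. The identity component of $\bH(\R)$ is $H$, and the Lie algebra over $\Q$ is $\hf$. The letters $C$ and $c$ stand for large and small positive constants, which may change from line to line.

Let $\bG$ be connected, adjoint and $\Q$-simple, of dimension $N$ and absolute rank $r$. Put $d=N-r$. We fix a basis of a lattice $\gf_\Z\subset\gf$ which is closed under brackets, and we view $\bG\subset\SL_N$ by the adjoint representation. For $g\in\bG(\R)$ let $\|g\|$ be the operator norm. We write $B_\delta$ for the ball of radius $\delta$ about $1$ in a right invariant Riemannian metric on $G$.

On a rational representation $V$ with a chosen basis we use the Euclidean norm at infinity and the maximum norm at each prime. For $z\in\bG(\A)$ and $0\ne w\in V$ put
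$$\|zw\|=\prod_v\|z_vw\|_v\,.$$
This depends only on the line $\Q w$. For a subspace $\lf\subset\gf$ let $v_\lf$ span its top exterior power. If $g\in G$, then $\|gv_\lf\|$ is the covolume of $g(\lf\cap\gf_\Z)$ in $g\lf_\R$.

\subsection{Spaces of maximal rank}

\begin{definition}\label{def-max}
Let $\bH\subsetneq\bG$ be connected and reductive, without non-trivial rational characters. We say that $Z=G/H$ is of {\rm maximal rank} if $\bH$ contains a maximal torus of $\bG$. In that case we put
$$D_H(g)=\min_{\hf\subset\lf\subsetneq\gf}\|gv_\lf\|\qquad(g\in\bG(\A)),$$
where $\lf$ runs over the rational subalgebras.
\end{definition}

Such a group $\bH$ contains a maximal torus $\bT$ which is anisotropic over $\Q$ (\cite{PR}, Thm.~6.21 and Sect.~7.1). Anisotropy means that every Galois orbit of characters of $\bT$ has sum zero. The subalgebras $\lf\supset\tf$ are sums of $\tf$ and root spaces, so they are finite in number.

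\begin{lemma}\label{lem-closed}
Let $\bT\subset\bG$ be an anisotropic maximal torus and $V$ a rational representation of $\bG$.
\begin{enumerate}
\item If $W\subset V$ is a rational $\bT$-stable subspace, then the inclusion $\iota_W\in\Hom(W,V)$ has a closed $\bG(\C)$-orbit.
\item If $0\neq u\in V$ is fixed by $\bT$, then $\|zu\|\ge c$ for all $z\in\bG(\A)$, with $c$ depending only on $V$.
\item If $\lf\supset\tf$ is a rational subalgebra, then $v_\lf$ has a closed orbit, and its stabilizer is reductive with Lie algebra $\lf$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a Hermitian product on $V_\C$ which is invariant under a compact form of $\bG(\C)$ adapted to $\bT$. Let $(w_j)$ be an orthonormal basis of weight vectors in $W_\C$. The sum $\sum_j\la Yw_j,w_j\ra$ vanishes if $Y$ is a root vector. It vanishes for $Y\in\tf_\C$ by anisotropy. Hence (1) follows from the theorem of Kempf and Ness \cite{KN}.

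In (2) the orbit of $u$ is closed by (1). Therefore $I(u)\ne0$ for one of finitely many homogeneous integral generators $I$ of the invariants of $V$. The product formula gives $1=\prod_v|I(z_vu)|_v\ll\|zu\|^{\deg I}$.

In (3) the vector $v_\lf$ is fixed by $\bT$, so its orbit is closed and its stabilizer is reductive. It is annihilated by $\lf=\tf+[\lf,\lf]$, and $\lf$ is its own normalizer.
\end{proof}

We shall also use that a locally bounded semialgebraic function on a closed semialgebraic set has at most polynomial growth. In particular, if the complex orbit of a real vector $v$ is closed, then
\begin{equation}\label{select}
\text{every } v'\in Gv \text{ has the form } v'=gv \text{ with } \|g\|\ll(1+\|v'\|)^C .
\end{equation}

\subsection{Examples}

\subsubsection{Adjoint orbits}\label{ex-adj}
The centralizer of a non-zero semisimple element of $\gf$ has maximal rank. Let $\bG=\PGL_n$, and let $x\in M_n(\Q)$ generate a field $k$ of degree $n$. Its centralizer $\bT$, with rational points $k^\times/\Q^\times$, is anisotropic. By Lemma \ref{lem-closed}(3), the roots of a rational subalgebra $\lf\supset\tf$ define a Galois stable equivalence relation on the $n$ embeddings of $k$. Hence $\lf$ is the centralizer of a subfield. If $k$ is {\it primitive}, that is, without intermediate subfields, then $D_T(g)=\|gv_\tf\|$.

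\subsubsection{Spaces of spherical type}\label{ex-sph}
Up to isogeny and a choice of rational structure, the spherical spaces $\SP(n,\R)/(\SP(n-1,\R)\times \mathrm U(1))$ and $\mathrm{SO}(2k,2k+1)/\mathrm U(k,k)$ of \cite{KSS} are of maximal rank. On the first of these, unitary matrix coefficients need not be bounded. Indeed, let $\pi$ act on the even functions on $\R^{2n}\setminus\{0\}$ which are homogeneous of degree $-n$. This representation is unitary. Integration over the unit circle in the last symplectic plane is an $H$-fixed distribution vector. Its matrix coefficient with the vector $|x|^{-n}$ is $\gg e^{(n-2)t}$ at the element $\mathrm{diag}(e^t,e^{-t})$ of that plane.

\section{Toral measures}\label{sec-toral}

Let $X=\bG(\A)/\bG(\Q)$, with Haar probability measure $m$. Put $K_p=\bG(\Q_p)\cap\SL_N(\Z_p)$, and fix an open subgroup $K\subset\prod_pK_p$. In Sections \ref{sec-toral}--\ref{sec-density} and \ref{sec-packets} all constants depend only on $\bG$ and $K$. The word {\it large} means larger than such a constant.

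A point $y=z\bG(\Q)$ determines the unimodular lattice
$$\Lambda_y=z_\infty\big(\gf\cap z_f^{-1}\gf_{\hat\Z}\big)\subset\gf_\R .$$
Let $\hgt(y)$ be the reciprocal of its first minimum. By reduction theory (\cite{PR}, Ch.~4 and 5) there is a compact set $\Omega_f\subset\bG(\A_f)$, left invariant under $\prod_pK_p$, such that every $y$ has a representative in
$$\Omega_R:=\{z\in\bG(\A)\mid z_f\in\Omega_f,\ \|z_\infty\|\le R\}$$
with $R\ll\hgt(y)^C$. Let $X_R$ be the image of $\Omega_R$ in $X$. Let $M_0$ be a common denominator for the elements of $\Omega_f$ and their inverses. We fix a large $p_0>M_0$ such that for $p\ge p_0$ the group $\bG$ is semisimple over $\Z_p$ and $K_p\subset K$.

\begin{definition}
A {\rm toral measure} is a measure $\nu=g\mu_\bT$ on $X$, where $\bT\subset\bG$ is an anisotropic maximal torus, $\mu_\bT$ is the Haar probability measure of $\bT(\A)/\bT(\Q)$, and $g\in\bG(\A)$. We put
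$$\disc(\nu)=\|gv_\tf\|,\qquad D(\nu)=D_T(g),\qquad \ell=\log(3+\disc(\nu)).$$
\end{definition}

Note that $1\ll D(\nu)\le\disc(\nu)$. We fix a toral measure $\nu$ until the end of Section \ref{sec-density}.

\subsection{Good primes}
Let $F$ be the splitting field of $\bT$. Its degree is at most the order $m_0$ of the automorphism group of the root system. Let $V=\bigwedge\End(\gf)$, where $\bG$ acts on $\End(\gf)$ by left multiplication. It contains $\bigwedge\gf$. Let $\Psi$ be the set of weights of $\bT$ in $V$. It contains $0$ and the roots.

We call a cocharacter of $\bT$ {\it generic} if it is not orthogonal to an entire Galois orbit in $\Psi\setminus\{0\}$. We call it {\it small} if it is a non-zero cocharacter of one simple factor of $\bG$ over $\overline\Q$, and is either minuscule or, in the types $G_2$, $F_4$ and $E_8$, the coroot of a long root.

\begin{definition}\label{def-good}
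A prime $p$ is {\rm good} if $\bG$ splits over $\Q_p$ and, for some embedding $F\subset\overline\Q_p$, the torus $\bT$ has a generic cocharacter $\lambda_p$ and a small cocharacter $\lambda'_p$, both defined over $\Q_p$.

We let $R_\nu$ be the infimum of the $R\ge\ell$ such that, for all $P\ge R$, the interval $[P,2P]$ contains at least $P/(2m_0\log P)$ good primes.
\end{definition}

Only finitely many Galois actions on the character lattice can occur. Hence we may assume $|\la\chi,\lambda_p\ra|\le C$ for all $\chi\in\Psi$. Primes which split completely in $F$ are good. By Chebotarev's theorem $R_\nu$ is therefore finite, and
\begin{equation}\label{Rfixed}
R_\nu\le C_\bT\,\ell
\end{equation}
with a constant that depends on $\bT$ but not on $g$.

\begin{lemma}\label{lem-gen}
There exists $x_0\in\tf$ such that the numbers $d\chi(x_0)$, $\chi\in\Psi$, are distinct, and such that $\xi:=gx_0$ satisfies $\xi_f\in\gf_{\hat\Z}$ and $\|\xi_\infty\|\ll\disc(\nu)$.
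\end{lemma}

\begin{proof}
The lattice $g_\infty(\tf\cap g_f^{-1}\gf_{\hat\Z})$ has covolume $\disc(\nu)$. For a non-zero vector $x$ in it, $\ad x$ is semisimple with an integral characteristic polynomial, so $\|x\|\gg1$. By Minkowski's second theorem the lattice contains $r$ independent vectors of length $\ll\disc(\nu)$. Some combination of them with bounded integral coefficients avoids the $O(1)$ hyperplanes $d\chi=d\chi'$.
\end{proof}

The numbers $d\chi(x_0)$ are algebraic integers. They generate $F$, and their conjugates have size $e^{O(\ell)}$. Call a good prime $p\ge p_0$ {\it admissible} if it does not divide the rational integer
$$\prod_{\chi\ne\chi'}\big(d\chi(x_0)-d\chi'(x_0)\big).$$
Only $O(\ell)$ primes divide this integer. Thus the set $\cP$ of admissible primes in $[P,2P]$ satisfies
\begin{equation}\label{manyprimes}
|\cP|\gg P/\log P\qquad\text{if $P\ge R_\nu^2$ is large.}
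\end{equation}

Let $p$ be admissible. Then $p$ is unramified in $F$, and the spectral projections of $\xi_p$ on $V$ are $p$-integral. In particular $g_p\bT g_p^{-1}$ extends to a maximal torus of $\bG$ over $\Z_p$. We put
$$a_p=g_p\lambda_p(p)g_p^{-1},\qquad b_p=g_p\lambda_p'(p)g_p^{-1}.$$
These elements of $\bG(\Q_p)$ preserve $\nu$ and fix $\xi$.

If $z\in\bG(\A)$ represents a point of $\supp\nu$, then $z=gt\gamma^{-1}$ with $t\in\bT(\A)$ and $\gamma\in\bG(\Q)$. Hence
$$x(z):=z^{-1}\xi=\gamma x_0$$
is a rational point of the orbit $\bZ:=\bG(\C)x_0$. This orbit is a closed irreducible subvariety of $\gf_\C$ of dimension $d$ and bounded degree. For $z\in\Omega_R$ we have
\begin{equation}\label{size x}
M_0\,x(z)\in\gf_\Z,\qquad\log(2+\|x(z)\|_\infty)\ll\ell+\log R .
\end{equation}

\subsection{Expansion and recurrence}
Most of the elements $a_p$ expand any given rational vector.

\begin{lemma}\label{lem-expand}
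Let $z$ represent a point of $\supp\nu$, and let $0\ne w\in V$.
\begin{enumerate}
\item We have $\|zw\|\gg e^{-C\ell}$.
\item If $x(z)w=0$, then $w$ is fixed by the centralizer of $x(z)$, and $\|zw\|\gg1$.
\item If $x(z)w\ne0$, then $\|a_p^{\pm1}zw\|\ge p\|zw\|$ holds with both signs for all but $O(\ell+\log(2+\|zw\|))$ admissible primes $p$.
\end{enumerate}
\end{lemma}

\begin{proof}
Replacing $(z,w)$ by $(z\gamma,\gamma^{-1}w)$ we may assume that $z\in g\bT(\A)$ and $x(z)=x_0$. Since $d\chi(x_0)\ne0$ for $\chi\neq0$, (2) follows from Lemma \ref{lem-closed}(2).

Put $Q_\chi(s)=\prod_{\chi'\ne\chi}(s-d\chi'(x_0))$. Then $Q_\chi(x_0)w$ is a non-zero multiple of the $\chi$-component of $w$. Let $\Psi_w$ be the Galois stable set of weights which occur in $w$. For $\chi\in\Psi_w$ form the product
$$u=\prod_{\sigma\in\Gal(F/\Q)}Q_{\sigma\chi}(x_0)w\ \in\ S^{[F:\Q]}V .$$
It is rational and non-zero, and it is fixed by $\bT$ because $\sum_\sigma\sigma\chi=0$. At each place, $z_vu=\prod_\sigma Q_{\sigma\chi}(\xi_v)z_vw$. The operators $Q_{\sigma\chi}(\xi_v)$ have norm at most $1$ at the finite places, and norm $e^{O(\ell)}$ at infinity.

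Let $\mathcal E_\chi$ be the set of admissible primes at which the $\chi$-component of $z_pw$, relative to $g_p\bT g_p^{-1}$, has smaller norm than $z_pw$. At such a prime the factor with $\sigma=1$ gains at least $p^{-1}$, as $p$ is unramified. Lemma \ref{lem-closed}(2) now gives
$$1\ll\|zu\|\ll e^{C\ell}\,\|zw\|^{[F:\Q]}\prod_{p\in\mathcal E_\chi}p^{-1}.$$
This proves (1), and it shows that $|\mathcal E_\chi|\ll\ell+\log(2+\|zw\|)$.

Assume $x_0w\ne0$, and let $p$ be admissible and outside all the sets $\mathcal E_\chi$. The set $\Psi_w$ contains a Galois orbit of non-zero weights. This orbit has sum zero, and $\lambda_p$ is generic. Hence $\la\chi,\lambda_p\ra$ takes both signs on $\Psi_w$. The element $a_p$ multiplies the $\chi$-component of $z_pw$ by $p^{\la\chi,\lambda_p\ra}$, and that component has the same norm as $z_pw$. This gives (3).
\end{proof}

For $p\ne q$ the elements $a_p$ and $a_q$ act at different places. Hence, if $x(z)w\ne0$, then
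\begin{equation}\label{fewpairs}
\#\{(p,q)\in\cP^2\mid\|a_pa_q^{-1}zw\|<P^2\|zw\|\}\ll\big(\ell+\log(2+\|zw\|)\big)|\cP| .
\end{equation}
We shall play this against the following recurrence.

\begin{lemma}\label{lem-recur}
Let $E\subset X$ be a Borel set with $\nu(E)>0$. Then there exists $y\in E$ such that $a_pa_q^{-1}y\in E$ for at least $\nu(E)|\cP|^2$ pairs $(p,q)\in\cP^2$.
\end{lemma}

\begin{proof}
By invariance and the Cauchy--Schwarz inequality,
$$\sum_{p,q}\nu\{y\in E\mid a_pa_q^{-1}y\in E\}=\int\Big(\sum_p1_E(a_py)\Big)^2d\nu(y)\ge\nu(E)^2|\cP|^2.\qedhere$$
\end{proof}

A first consequence is that little mass lies in the cusp.

\begin{prop}\label{prop-cusp}
If $R\ge R_\nu$ is large, then $\nu(X\setminus X_{R^C})\le1/R$.
\end{prop}

\begin{proof}
Take $P=R^4$. The elements $(a_pa_q^{-1})^{\pm1}$ with $p,q\in\cP$ increase norms in $V$ by a factor of at most $M=P^{O(1)}$. The covolumes of the primitive sublattices of rank $i$ in $\Lambda_y$, where $y=z\bG(\Q)$, are the numbers $\|zv_\lf\|$ for the rational subspaces $\lf\subset\gf$ of dimension $i$.

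Let $E_{ij}$ be the set of $y\in\supp\nu$ for which one such subspace has $2^{-j-1}\le\|zv_\lf\|<2^{-j}$, whereas all others have covolume at least $M2^{-j}$. We only consider $j$ so large that Lemma \ref{lem-expand}(2) forces $x(z)v_\lf\ne0$. By Lemma \ref{lem-expand}(1) only $O(\ell)$ of the sets $E_{ij}$ are non-empty.

Suppose that $y$ and $a_pa_q^{-1}y$ both lie in $E_{ij}$. By the choice of $M$ their distinguished subspaces agree, and so $\|a_pa_q^{-1}zv_\lf\|\le2\|zv_\lf\|$. By (\ref{fewpairs}) and Lemma \ref{lem-recur} we obtain $\nu(E_{ij})\ll\ell/|\cP|$. The union of the $E_{ij}$ thus has measure $\ll\ell^2/|\cP|$, which is less than $1/R$ by (\ref{manyprimes}).

It remains to see that this union contains all $y\in\supp\nu$ with $\hgt(y)>R^C$. Let $s_1\le\dots\le s_N$ be the successive minima of $\Lambda_y$. Since $s_N\ge1$, there is an $i$ with $s_i\le1$ and $s_{i+1}/s_i\ge\hgt(y)^{1/N}$. The first $i$ minimal vectors span a subspace of covolume at most $s_1\cdots s_i\le\hgt(y)^{-1}$. By Minkowski's second theorem every other subspace of dimension $i$ has covolume $\gg s_1\cdots s_{i-1}s_{i+1}$. Hence $y\in E_{ij}$ for some $j$, if $C$ is large.
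\end{proof}

\section{Bounds for the mass of subvarieties}

In this section we show that the points $x(z)$ do not concentrate on a subvariety of small degree. For a closed subvariety $\bY\subset\bZ$ over $\C$ let
$$X_R(\bY)=\{z\bG(\Q)\in\supp\nu\mid z\in\Omega_R,\ x(z)\in\bY\}.$$
We use B\'ezout's inequality: the degrees of the components of the intersection of two irreducible varieties add up to at most the product of their degrees (\cite{Fu}, Ex.~12.3.1).

\begin{theorem}\label{thm-subvar}
There is a constant $A_0$ with the following property. Let $R\ge R_\nu$ be large, with $R^{A_0}\le D(\nu)$. Then
$$\nu(X_R(\bY))\le1/R$$
for every irreducible subvariety $\bY\subsetneq\bZ$ of degree at most $R$.
\end{theorem}

\begin{rmk}
The variety $\bY$ is arbitrary. Nothing is assumed about its field of definition or the size of its equations.
\end{rmk}

\begin{proof}
We use induction on $\dim\bY$, starting from the empty set, and enlarge $A_0$ at each step. Suppose that $\nu(X_R(\bY))>1/R$. Choose $C_1$ such that
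\begin{equation}\label{distort}
\|z'w\|\le R^{C_1}\|zw\|\qquad(z,z'\in\Omega_R,\ 0\neq w\in V),
\end{equation}
and take $P=R^{C_1+3}$.

We first find many rational elements which stabilize $\bY$. Suppose that $y$ and $a_pa_q^{-1}y$ both lie in $X_R(\bY)$, where $p,q\in\cP$. Let $z,z'\in\Omega_R$ be representatives with $x(z),x(z')\in\bY$. Then
\begin{equation}\label{return}
a_pa_q^{-1}z=z'\gamma,\qquad x(z')=\gamma\,x(z),
\end{equation}
for some $\gamma\in\bG(\Q)$. The second equation follows from the first, because $a_pa_q^{-1}$ fixes $\xi$. The entries of $\gamma$ have numerators and denominators of size $P^{O(1)}$. Hence $\gamma$ belongs to a set $\mathcal S$ of $P^{O(1)}$ elements which does not depend on $y$.

If $\gamma\in\mathcal S$ and $\gamma\bY\ne\bY$, then $\bY\cap\gamma^{-1}\bY$ has at most $R^2$ components $\bY'$. They have degree at most $R^2$ and smaller dimension than $\bY$. Apply the induction hypothesis with $R'=2R^3|\mathcal S|$, which is $R^{O(1)}$. It shows that the union of all the sets $X_{R'}(\bY')$, for all such $\gamma$, has measure at most $1/(2R)$. Remove this union from $X_R(\bY)$, and call the rest $E$.

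By Lemma \ref{lem-recur} some $y\in E$ satisfies $a_pa_q^{-1}y\in E$ for at least $|\cP|^2/(2R)$ pairs $(p,q)$. Fix $y$ and its representative $z$, and let $\Sigma$ be the set of the elements $\gamma$ in (\ref{return}) for these pairs. For $\gamma\in\Sigma$ we have $x(z)\in\bY\cap\gamma^{-1}\bY$. By the definition of $E$,
\begin{equation}\label{stab}
\gamma\bY=\bY\qquad(\gamma\in\Sigma).
\end{equation}
If $p\ne q$, then $p$ and $q$ are the only primes $\ge p_0$ in the denominators of $\gamma$. Thus $|\Sigma|\gg|\cP|^2/R$, which is large. The finite subgroups of $\GL_N(\Q)$ have bounded order, so $\Sigma$ generates an infinite group.

Next we show that this group is Zariski dense. Let $\cA\subset\End(\gf)$ be the unital $\Q$-algebra generated by $\Sigma$. It is spanned by products of at most $N^2$ elements of $\Sigma$. Its top exterior power is therefore spanned by an integral vector $w\in V$ of size $P^{O(1)}$. For $\gamma\in\Sigma$ we have $\gamma\cA=\cA$, and so $\gamma w\in\Q^\times w$. By (\ref{return}) and (\ref{distort}),
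$$\|a_pa_q^{-1}zw\|=\|z'w\|\le R^{C_1}\|zw\|<P^2\|zw\|$$
for all our pairs. If $x(z)w\ne0$, then (\ref{fewpairs}) gives $|\cP|/R\ll\ell+\log P$. This contradicts (\ref{manyprimes}), since $P\ge R^3$ and $\ell\le R$. Hence $x(z)w=0$.

Write $z=gt\gamma_0^{-1}$ with $t\in\bT(\A)$ and $\gamma_0\in\bG(\Q)$. By Lemma \ref{lem-expand}(2) the subalgebra
$$\mf=\{Y\in\gf\mid Yw=0\}$$
contains $\gamma_0\tf$. It is defined by linear equations with integral coefficients of size $P^{O(1)}$, so $\|zv_\mf\|\le P^{O(1)}$. Now $\lf=\gamma_0^{-1}\mf$ contains $\tf$, and $\bT$ fixes $v_\lf$. Hence $\|gv_\lf\|=\|zv_\mf\|$, which is less than $D(\nu)$ if $A_0$ is large. By the definition of $D(\nu)$ this forces $\mf=\gf$.

Thus $\bG$ fixes $w$. Since $1\in\cA$, we get $\bG(\Q)\subset\cA$. Every rational subspace of $\gf$ which is stable under $\Sigma$ is then an ideal. This applies to the Lie algebra of the Zariski closure of the group generated by $\Sigma$, which is not zero. As $\bG$ is $\Q$-simple, that closure is $\bG$. By (\ref{stab}) the variety $\bY$ is $\bG$-stable. Hence $\bY=\bZ$, a contradiction.
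\end{proof}

\section{Bounds for densities}\label{sec-density}

The main estimate of the paper is proved in this section. We need two lemmas.

\subsection{An inverse sieve}
The first lemma is a simple variant of the argument in \cite{Wa}.

\begin{lemma}\label{lem-sieve}
Let $0<\epsilon<1$. For each $p\in\cP$ let $E_p\subset\gf_{\F_p}$ be a set with $|E_p|\le P^{d-\epsilon}$. Then there is a polynomial $\varphi$ on $\gf$ of degree $\ll P$, which does not vanish identically on $M_0\bZ$, such that every $x\in\gf_\Z$ with $\varphi(x)\ne0$ satisfies
$$\#\{p\in\cP\mid x\bmod p\in E_p\}\ll P^{1-\epsilon/(d+1)}\log(2+\|x\|_\infty).$$
\end{lemma}

\begin{proof}
Choose $d$ coordinates on $\gf$ which are algebraically independent on $M_0\bZ$, and let $n=\lceil P^{1-\epsilon/(d+1)}\rceil$. Consider the polynomials in these coordinates of degree less than $n$ in each variable, with integral coefficients in $[0,e^{Cn}]$. There are at least $\exp(Cn^{d+1})$ of them. The number of possible systems of values modulo $p$ on all the sets $E_p$ is
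$$\prod_{p\in\cP}p^{|E_p|}\le\exp\big(O(P^{d+1-\epsilon})\big)=\exp\big(O(n^{d+1})\big).$$
If $C$ is large, two of the polynomials have the same values. Let $\varphi$ be their difference. Then $p$ divides $\varphi(x)$ whenever $x\bmod p\in E_p$, and $\log|\varphi(x)|\ll n\log(2+\|x\|_\infty)$.
\end{proof}

\subsection{Hecke operators}
Let $\bG(\A)^+$ be the image in $\bG(\A)$ of the adelic points of the simply connected cover. It is a normal subgroup, and $K\bG(\A)^+$ has finitely many orbits on $X$, all of them open. Let $\Pi$ be the orthogonal projection of $L^2(X)$ onto the $\bG(\A)^+$-invariant functions. For an admissible prime $p$ and $b=b_p^{\pm1}$ put $J=K_p\cap b^{-1}K_pb$, and define, for $K_p$-invariant $\phi$,
$$\cT_b\phi(y)=\int_{K_p}\phi(bky)\,dk=\frac1{[K_p:J]}\sum_{k\in J\backslash K_p}\phi(bky).$$
Let $e$ be the number of roots which are positive on $\lambda'_p$. Put $\Delta=0$ if $\lambda_p'$ is minuscule, and $\Delta=1$ otherwise.

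\begin{lemma}\label{lem-hecke}
With this notation:
\begin{enumerate}
\item The orbit $J\xi_p$ meets $O(p^{d-e})$ residue classes modulo $p$.
\item $[K_p:J]\ll p^{e+\Delta}$.
\item If $\Pi\phi=0$, then $\|\cT_b\phi\|_2\ll p^{-\Delta-1/4}\|\phi\|_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
The reduction of $J$ lies in a parabolic subgroup of codimension $e$ defined by $\lambda'_p$. That subgroup has $O(p^{N-e})$ points over $\F_p$. It contains the reduction of $g_p\bT g_p^{-1}$, which fixes $\xi_p$ and has at least $(p-1)^r$ points. This gives (1). For (2) we use that the index is $\asymp p^{\sum_\alpha\max(\la\alpha,\lambda_p'\ra,0)}$, and that the exponent equals $e+\Delta$.

For (3) let $G_p$ be the split simple factor of $\bG(\Q_p)$ which contains $b$. Let $G_p^+$ be its subgroup generated by unipotent elements. By strong approximation, $\ker\Pi$ has no non-zero $G_p^+$-fixed vector. If $G_p$ has rank one, then (3) is the bound of Gelbart and Jacquet \cite{GJ} towards the Ramanujan conjecture, combined with the Jacquet--Langlands correspondence (see \cite{COU}).

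In higher rank we use Oh's theorem (\cite{Oh}, Thm.~1.1). Take $\lambda'_p$ dominant. The theorem implies, for any set of strongly orthogonal positive roots $\alpha_i$, that $\cT_b$ has norm $\ll\prod_ip^{-\la\alpha_i,\lambda_p'\ra/2}$ in a unitary representation without $G_p^+$-fixed vectors. If $\lambda_p'$ is minuscule, the highest root gives $p^{-1/2}$. In $F_4$ and $E_8$ the highest root can be written as $e_1+e_2$ in a subsystem $D_4$ of long roots. The four roots $e_1\pm e_3$ and $e_2\pm e_4$ then give $p^{-2}$.

For $G_2$ we use the unitary dual, which was determined by Mui\'c \cite{Mu}. It shows that the Satake parameter of a non-trivial unramified unitary representation has eigenvalues of modulus at most $p$ in the seven-dimensional representation of the dual group. The eigenvalue of $\cT_b$ is $O(p^{-3}(1+|\mathrm{tr}|))$, where $\mathrm{tr}$ is the trace in that representation. This again gives $p^{-2}$.
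\end{proof}

\subsection{The main estimate}

\begin{theorem}\label{thm-density}
There are constants $A,\eta>0$ such that the following holds for every toral measure $\nu$. Let $P\ge R_\nu^A$ and $0<\delta\le1/P$. Let $K'\subset K$ be an open subgroup which contains $K_p$ for all primes $p\in[P,2P]$, and which satisfies $K'\bG(\A)^+=K\bG(\A)^+$. Assume that
$$\big([K:K']/\delta\big)^A\le D(\nu).$$
Then for all Borel sets $E\subset X$,
\begin{equation}\label{density}
\nu(E)\ll P^2\,m(B_\delta K'E)+P^{-\eta}.
\end{equation}
\end{theorem}

\begin{rmk}
The strength of (\ref{density}) is that $P$ may be much smaller than $1/\delta$. Under GRH it can be a power of $\log\disc(\nu)$, while $1/\delta$ is a power of $D(\nu)$.
\end{rmk}

\begin{proof}
We may assume that $P$ is large. By Proposition \ref{prop-cusp} there is $Y=P^{O(1)}$ with $\nu(X\setminus X_Y)\le1/P$.

We begin by cutting $X_Y$ into cells. Let $\delta_1=\delta^{C}$ and $U_i=B_{i\delta_1}K'$. If $C$ is large, then $u\mapsto uy$ is injective on $U_2$ for every $y\in X_Y$. Indeed, an element of $\bG(\Q)$ with bounded denominators which is close to $1$ at infinity is equal to $1$. Hence
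$$v:=m(U_1y)\asymp\delta_1^N[K:K']^{-1}$$
is independent of $y\in X_Y$, and $m(U_5y)\ll v$. The hypothesis on $D(\nu)$ gives $\log(1/v)\ll\ell$ and $\log Y\ll\ell$.

Choose a maximal family of points $y_i\in X_Y$ for which the sets $U_1y_i$ are disjoint. It has at most $1/v$ members. Partition $X_Y$ into Borel sets $C_i\subset U_2y_i$. Let $z_i\in\Omega_Y$ represent $y_i$. For $y=uy_i\in C_i\cap\supp\nu$, with $u\in U_2$, we put $x(y)=x(uz_i)$. Note that $uz_i\in\Omega_{2Y}$.

Next we choose the prime. Call $y\in C_i\cap\supp\nu$ {\it $p$-bad} if
$$\nu\{y'\in C_i\mid x(y')\equiv x(y)\bmod p\}>P^{1/8-d}\,\nu(C_i).$$
For each $i$ and $p$, the bad points occupy at most $P^{d-1/8}$ residue classes. Lemma \ref{lem-sieve} and (\ref{size x}) provide a polynomial $\varphi_i$ such that every $y\in C_i$ with $\varphi_i(M_0x(y))\ne0$ is bad for only $O(\ell P^{1-1/(8d+8)})$ primes in $\cP$.

The zero set of $\varphi_i(M_0\,\cdot)$ in $\bZ$ has $O(P)$ components, each of degree $O(P)$. Apply Theorem \ref{thm-subvar} to them with $R=P^2/v$. This is allowed if $A$ is large. Summing over the components and the cells, we find that the points $y$ with $\varphi_i(M_0x(y))=0$ have total mass $\ll P/(vR)=1/P$. Averaging over $\cP$ and using (\ref{manyprimes}), we obtain a prime $p\in\cP$ with
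\begin{equation}\label{badmass}
\nu\{y\mid y\text{ is $p$-bad}\}\ll P^{-1}+\ell P^{-1/(8d+8)}\log P .
\end{equation}
We fix this prime.

Now sort the cells by their mass. A cell has level $0$ if $\nu(C_i)<2v$. It has level $j\ge1$ if $2^jv\le\nu(C_i)<2^{j+1}v$. There are $O(\ell)$ levels, and at most $2^{-j}/v$ cells have level $j$. Let $L_j$ be the union of these cells, and $L_j'$ the union of the corresponding sets $U_1y_i$. Then
\begin{equation}\label{levels}
m(L_j')\le2^{-j},\qquad m(U_3L_j)\ll2^{-j}.
\end{equation}
We claim that for $b=b_p^{\pm1}$,
\begin{equation}\label{claim}
\nu\{y\in L_j\text{ not bad}\mid by\in L_k\}\ll P^{-1/8}\qquad\text{if } j\le k \text{ and } 2^k\ge P^{5/4}.
\end{equation}

Let $C_i$ have level $j$, and write its points as $y=uy_i$. Fix a coset $Jk_0\subset K_p$. If $u_p\in Jk_0$, then $x(y)\in z_{i,p}^{-1}k_0^{-1}J\xi_p$. By Lemma \ref{lem-hecke}(1) this leaves $O(P^{d-e})$ residue classes. Hence the points of $C_i$ which are not bad and have $u_p\in Jk_0$ have mass $\ll P^{1/8-e}\,2^jv$.

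If one of these points satisfies $by\in L_k$, then $bk_0y_i\in U_2L_k$. This is because $bu_p\in K_pbk_0$, and the other components of $u$ commute with $b$. The number of cosets for which this happens is thus at most
$$[K_p:J]\,\cT_b1_{U_2L_k}(y_i)\le[K_p:J]\,\cT_b\phi(y')\qquad(y'\in U_1y_i),$$
where $\phi=1_{U_3L_k}$. Average over $y'$, sum over $i$, and use Lemma \ref{lem-hecke}(2). It follows that the left side of (\ref{claim}) is
$$\ll2^jP^{1/8+\Delta}\,\la\cT_b\phi,1_{L_j'}\ra .$$
The function $\Pi\phi$ is invariant under $K'\bG(\A)^+=K\bG(\A)^+$, so it is bounded by $O(m(\phi))$. By Lemma \ref{lem-hecke}(3) and (\ref{levels}), the last expression is
$$\ll2^jP^{1/8+\Delta}\big(2^{-j-k}+P^{-\Delta-1/4}2^{-(j+k)/2}\big)\le P^{9/8}2^{-k}+P^{-1/8}.$$
This proves (\ref{claim}).

Call a level $k$ {\it heavy} if $2^k\ge P^{5/4}$. Let $y$ be a point of heavy level such that $y$ and $b_py$ both lie in $X_Y$ and are not bad. If the level of $y$ is at most that of $b_py$, then $y$ is counted in (\ref{claim}) with $b=b_p$. Otherwise $b_py$ is counted in (\ref{claim}) with $b=b_p^{-1}$. Since $b_p$ preserves $\nu$, we conclude from (\ref{badmass}) that the heavy cells have total mass
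$$\ll\ell^2P^{-1/8}+\ell P^{-1/(8d+8)}\log P+P^{-1}.$$
As $\ell\le P^{1/A}$, this is $\ll P^{-\eta}$ with $\eta=1/(10d+10)$, if $A$ is large.

Finally, every other cell has mass $\ll P^2v$. If it meets $E$, then $U_1y_i\subset U_3E\subset B_\delta K'E$. The sets $U_1y_i$ are disjoint and have measure $v$, so (\ref{density}) follows.
\end{proof}

\section{Translates and lattice counting}

In this section $G$ has no compact factors, $\Gamma\subset G$ is commensurable with $\bG(\Z)$, and $Z=G/H$ is of maximal rank. Let $m_\Gamma$ be the Haar probability measure on $G/\Gamma$, and $\mu_H$ the $H$-invariant probability measure on $H\Gamma/\Gamma$. We fix an anisotropic maximal torus $\bT\subset\bH$. Constants may now depend on $\bH$, $\bT$ and $\Gamma$. The norm $\|f\|_{C^s}$ is the supremum of the derivatives of $f$ of order at most $s$ for the left action of $G$.

The lattice $\Gamma$ is irreducible, and we use the following form of mixing (\cite{KM2}, \cite{KS}). There are $s$ and $\sigma>0$ such that
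\begin{equation}\label{mixing}
|\la hf,f\ra|\ll\|h\|^{-\sigma}\|f\|_{C^s}^2\qquad(h\in G,\ m_\Gamma(f)=0).
\end{equation}

\subsection{Equidistribution of translates}

\begin{theorem}\label{thm-translates}
There exist $s$ and $\kappa>0$ such that
$$\big|g\mu_H(f)-m_\Gamma(f)\big|\ll\|f\|_{C^s}\,\log(2+\|g\|)\,D_H(g)^{-\kappa}$$
for all $g\in G$ and all smooth functions $f$ on $G/\Gamma$.
\end{theorem}

\begin{rmk}
The lattice need not be a congruence subgroup. The Hecke operators enter only through the upper bound (\ref{density}), and an upper bound passes to finite covers.
\end{rmk}

The following lemma reduces the density estimate for $H$ to that for $T$.

\begin{lemma}\label{lem-HtoT}
Let $B\subset H$ be a compact neighborhood of $1$. There exists $c>0$ such that for all $g\in G$,
$$\vol\{h\in B\mid D_T(gh)<D_H(g)^c\}\ll D_H(g)^{-c}.$$
\end{lemma}

\begin{proof}
Fix one of the finitely many rational subalgebras $\lf$ with $\tf\subset\lf\subsetneq\gf$. Let $W$ be the span of $\bH v_\lf$, and let $\bM$ be the stabilizer of $\iota_W$. Then $\bH$ normalizes $\bM$, and $\mf\subset\lf$. The subalgebra $\lf'=\mf+\hf$ is proper. Otherwise $\mf$ would be a proper ideal of $\gf$, hence zero, and we would have $\hf=\gf$.

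By Lemma \ref{lem-closed}(3) the group $\bM\bH$ multiplies $v_{\lf'}$ by roots of unity. Hence $\|gv_{\lf'}\|$ is a continuous semialgebraic function of $g\iota_W$ on the orbit of $\iota_W$, which is closed by Lemma \ref{lem-closed}(1). Since $Bv_\lf$ spans $W_\R$, we obtain
$$D_H(g)\le\|gv_{\lf'}\|\ll\|g\iota_W\|^C\ll\sup_{h\in B}\|ghv_\lf\|^C .$$
The functions $\psi(h)=\|ghv_\lf\|^2$, $g\in G$, lie in a finite dimensional space of analytic functions on the connected group $H$. In such a space
$$\vol\{h\in B\mid|\psi(h)|\le\epsilon\sup_B|\psi|\}\ll\epsilon^c$$
uniformly in $\psi\neq0$ (cf.~\cite{KM1}, Sect.~3). The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-translates}]
Write $D=D_H(g)$. We may assume that $m_\Gamma(f)=0$, that $\|f\|_{C^s}\le1$, that $D$ is large, and that $\log(2+\|g\|)\le D^\kappa$. Passing to a subgroup of finite index, we may also assume $\Gamma\subset\bG(\Z)$.

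We first transfer Theorem \ref{thm-density} to $G/\Gamma$. Let $K'=K=\prod_pK_p$. The natural map $G/\Gamma\to K\backslash X$ is equivariant and has fibers of bounded size over an open subset. The group $T\cdot(\bT(\A_f)\cap K)$ is open in $\bT(\A)$. Hence the image of $h\mu_T$ is dominated by a fixed multiple of the image of $h\mu_\bT$, for all $h\in G$. In view of (\ref{Rfixed}) we obtain, for Borel sets $E\subset G/\Gamma$,
\begin{equation}\label{densityT}
h\mu_T(E)\ll P^2m_\Gamma(B_\delta E)+P^{-\eta},
\end{equation}
provided $P\ge C\log^A(2+\|h\|)$, $\delta\le1/P$ and $\delta^{-A}\le D_T(h)$.

Next we average $f$. Since $\|gv_\hf\|\ge D$, some member $W_0$ of a fixed basis of $\hf\cap\gf_\Z$ satisfies $\|gW_0\|_\infty\ge D^{1/N}$. Put $W=gW_0/\|gW_0\|_\infty$ and $u_t=\exp(tW)$. This group preserves $g\mu_H$, and the eigenvalues of $\ad W$ are $O(D^{-1/N})$. Let $S=D^{c_1}$, where $c_1<1/N$ will be chosen small. For $|t|\le S$ the matrix $M=t\,\ad W$ has eigenvalues of modulus at most $1/10$. Express $e^M$ in terms of $M$, and $M$ in terms of $e^M$, by Cauchy's integral formula, and bound the resolvents by Cramer's rule. This gives
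$$|t|^{1/N}\ll\|u_t\|\ll(1+|t|)^N\qquad(|t|\le S).$$
Put
$$\bar f(y)=\frac1S\int_0^Sf(u_ty)\,dt .$$
Then $g\mu_H(\bar f)=g\mu_H(f)$, and $\bar f$ has Lipschitz constant $O(S^N)$. By (\ref{mixing}) we have $\|\bar f\|_2^2\ll S^{-4\beta}$ for some $\beta\in(0,1)$ which does not depend on $c_1$. Let
$$E=\{y\mid|\bar f(y)|>2S^{-\beta}\},\qquad\delta=S^{-N-2}.$$
On $B_\delta E$ we have $|\bar f|>S^{-\beta}$, so $m_\Gamma(B_\delta E)\ll S^{-2\beta}$. Since
$$|g\mu_H(f)|\le2S^{-\beta}+g\mu_H(E),$$
it remains to bound $g\mu_H(E)$ by a negative power of $D$.

Let $1\le R\le D$. By reduction theory, the image of $\{h\in H\mid\|h\|\le R\}$ has $\mu_H$-measure $1-O(R^{-c})$. As $T\Gamma/\Gamma$ is compact, it follows that
\begin{equation}\label{HfromT}
g\mu_H(E)\ll R^{-c}+\int_{h\in H,\ \|h\|\le CR}gh\mu_T(E)\,dh .
\end{equation}
The domain of integration is covered by $O(R^C)$ translates $h_0B$, and $D_H(gh_0)=D$. By Lemma \ref{lem-HtoT} we have $D_T(gh)\ge D^c$ outside a set of volume $O(R^CD^{-c})$. Choose $c_1$ so small that $\delta^{-A}\le D^c$. If $\kappa$ is small enough, we can then apply (\ref{densityT}) to $gh$ with $P=S^{\beta/2}$. Thus (\ref{HfromT}) is
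$$\ll R^{-c}+R^C\big(D^{-c}+S^{-\beta}+S^{-\beta\eta/2}\big).$$
Taking for $R$ a small power of $D$ completes the proof.
\end{proof}

\subsection{Counting on adjoint orbits}
Let $|\cdot|$ be any norm on $\gf_\R$.

\begin{theorem}\label{thm-count}
Let $v_0\in\gf$ be regular semisimple, with anisotropic centralizer $\bT$. There exist $c_0\ge0$ and $\kappa>0$ such that
$$\#\{v\in\Gamma v_0\mid|v|\le R\}=c_0R^{d/2}+O(R^{d/2-\kappa})\qquad(R\ge1).$$
\end{theorem}

\begin{proof}
Let $Z_R=\{gT\in G/T\mid|gv_0|\le R\}$. We first compute its volume. Harish-Chandra's theorem on invariant integrals \cite{HC} states the following for a real reductive Lie algebra. The orbital integral of a test function $\phi$, multiplied by the product of the positive roots, is smooth on the regular set of a Cartan subalgebra, and each of its derivatives is bounded there by a Schwartz seminorm of $\phi$. Hence the function
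$$I_\phi(t)=t^{d/2}\int_{G/T}\phi(t\,gv_0)\,dg\qquad(t>0)$$
and its derivative are $O(\|\phi\|_{C^s})$ for some $s$, if $\phi$ is supported in a fixed ball.

Thus $I_\phi(t)=\omega(\phi)+O(t\|\phi\|_{C^s})$, where $\omega$ is a non-negative Radon measure, homogeneous of degree $d/2$. Approximate the unit ball from inside and outside by smooth functions, at a scale which is a small negative power of $R$. By the homogeneity of $\omega$ this yields
\begin{equation}\label{volume}
\vol(Z_R)=\omega\{|v|\le1\}\,R^{d/2}+O(R^{d/2-c}).
\end{equation}

Next we show that $D_T$ is large on most of $Z_R$. Let $\lf$ be a rational subalgebra with $\tf\subset\lf\subsetneq\gf$, and let $L\subset G$ be the corresponding connected reductive subgroup. By the same theorem, $\{lT\in L/T\mid|lv_0|\le R\}$ has volume $O(R^{(d-1)/2})$ for $R\ge1$. If $\|gv_\lf\|\le M$, then by (\ref{select}) we have $g=g'l$ with $l\in L$ and $\|g'\|\ll M^C$. The cosets $g'L$ of this kind have measure $O(M^C)$ in $G/L$. Integration in stages gives, for $M\ge1$,
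$$\vol\{gT\in Z_R\mid D_T(g)\le M\}\ll M^CR^{(d-1)/2}.$$
Again by (\ref{select}), each point of $Z_R$ has a representative with $\|g\|\ll R^C$. Apply Theorem \ref{thm-translates} with $H=T$, and let $M$ be a small power of $R$. We obtain
\begin{equation}\label{average}
\int_{Z_R}\big|g\mu_T(f)-m_\Gamma(f)\big|\,dg\ll\|f\|_{C^s}R^{d/2-c}.
\end{equation}

The rest is the unfolding argument of \cite{DRS}. Let
$$n_R(h\Gamma)=\#\{v\in\Gamma v_0\mid|hv|\le R\}.$$
There is a constant $c_2>0$ such that
$$\int n_Rf\,dm_\Gamma=c_2\int_{Z_R}g\mu_T(f)\,dg .$$
Choose $f\ge0$ supported in $B_\epsilon\Gamma/\Gamma$, with $m_\Gamma(f)=1$ and $\|f\|_{C^s}\ll\epsilon^{-C}$. The left side then lies between $n_{(1-C\epsilon)R}(\Gamma)$ and $n_{(1+C\epsilon)R}(\Gamma)$. By (\ref{volume}) and (\ref{average}),
$$n_R(\Gamma)=c_0R^{d/2}+O\big(\epsilon R^{d/2}+\epsilon^{-C}R^{d/2-c}\big).$$
Take $\epsilon$ to be a small negative power of $R$.
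\end{proof}

\begin{cor}\label{cor-charpoly}
Let $\chi\in\Z[t]$ be monic and irreducible of degree $n\ge2$. Then $(\ref{T2})$ holds with $c_\chi>0$ and $\kappa>0$.
\end{cor}

\begin{proof}
By the theorem of Latimer and MacDuffee, the integral matrices with characteristic polynomial $\chi$ form finitely many conjugacy classes under $\SL_n(\Z)$. Subtracting the scalar part changes norms by $O(1)$. Apply Theorem \ref{thm-count} to each class, with $\bG=\PGL_n$ and $d=n(n-1)$ (see \ref{ex-adj}). The positivity of $c_\chi$ follows from \cite{EMS}.
\end{proof}

\section{Packets of torus orbits}\label{sec-packets}

We return to the setting of Section \ref{sec-toral} and let the torus vary. The group $G$ may again have compact factors. The real flow $u_t$ is replaced by an average over the elements $b_q$.

\begin{theorem}\label{thm-packets}
There exists $\kappa>0$ with the following property. Let $f$ be a $K$-invariant function on $X$ such that $|f|\le1$, and $|f(hy)-f(y)|\le\delta$ for all $\delta>0$, $h\in B_\delta$ and $y\in X$. Then for every toral measure $\nu$,
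$$|\nu(f)-\nu(\Pi f)|\ll R_\nu\exp\big(-\kappa\sqrt{\log(2+D(\nu))}\,\big).$$
If the Dedekind zeta function of the splitting field of $\bT$ satisfies the Riemann hypothesis, then $R_\nu\ll\ell^3$.
\end{theorem}

\begin{rmk}
The function $\Pi f$ is constant on each of the finitely many orbits of $K\bG(\A)^+$, and equals the mean of $f$ there. Under GRH the error tends to zero as soon as $D(\nu)\to\infty$ and $\log D(\nu)\ge C(\log\ell)^2$. We do not treat the remaining range, in which $\nu$ lies in an intermediate orbit of much smaller discriminant.
\end{rmk}

\begin{proof}
Replacing $f$ by $(f-\Pi f)/2$, we may assume $\Pi f=0$. We may also assume that $D(\nu)$ is large. Define $P$ by $\log P=c\sqrt{\log D(\nu)}$, with $c$ small. If $P<R_\nu^A$, the assertion is trivial for $\kappa\le c/(2A)$. So let $P\ge R_\nu^A$.

By (\ref{manyprimes}) there is a set $\mathcal Q$ of $k=\lceil13\log P\rceil$ admissible primes in $[3P,6P]$. For $I\subset\mathcal Q$ put $b_I=\prod_{q\in I}b_q$, and let
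$$\bar f(y)=2^{-k}\sum_{I\subset\mathcal Q}f(b_Iy).$$
Then $\nu(\bar f)=\nu(f)$, and $\bar f$ satisfies the same Lipschitz condition as $f$. It is invariant under the group $K'$ obtained from $K$ by replacing $K_q$ with $J_q=K_q\cap b_q^{-1}K_qb_q$ for each $q\in\mathcal Q$.

The group $J_q$ contains the $\Z_q$-points of a split maximal torus. Together with the root subgroups these generate $K_q$. Hence $K'\bG(\A)^+=K\bG(\A)^+$. Moreover $[K:K']\le P^{Ck}$ by Lemma \ref{lem-hecke}(2). If $c$ is small, Theorem \ref{thm-density} therefore applies with $\delta=1/P$.

By Lemma \ref{lem-hecke}(3), the Hecke operators at the primes in $\mathcal Q$ have norm at most $1/3$ on the $K$-invariant functions in $\ker\Pi$. Hence
$$\|\bar f\|_2^2\le4^{-k}\sum_{I,I'\subset\mathcal Q}3^{-|I\triangle I'|}=(2/3)^k\le P^{-5}.$$
Let $E=\{|\bar f|>2/P\}$. On $B_\delta K'E$ we have $|\bar f|>1/P$, so this set has measure at most $P^{-3}$. Now (\ref{density}) gives
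$$|\nu(f)|\le2/P+\nu(E)\ll P^{-\eta},$$
which is the asserted bound.

For the last statement, recall that $F$ is generated by a bounded number of algebraic integers whose conjugates have size $e^{O(\ell)}$. Hence $\log|\disc F|\ll\ell$. Under the Riemann hypothesis for $F$, the number of completely split primes up to $x$ is
$$\mathrm{Li}(x)/[F:\Q]+O\big(\sqrt x\,(\ell+\log x)\big)$$
by \cite{LO}. This gives $R_\nu\ll\ell^3$.
\end{proof}

\subsection{Number fields}
Let $k$ be a number field of degree $n\ge2$, and identify $k\otimes\R=\R^{r_1}\times\C^{r_2}$ with $\R^n$. Let $\af\subset k$ be a lattice with multiplier ring $\cO$. The lattices in $k$ which are locally homothetic to $\af$ define finitely many compact orbits of $(k\otimes\R)^\times$ in $X_n=\PGL_n(\R)/\PGL_n(\Z)$. Their union is the {\it packet} of $\af$, and it carries a natural probability measure $\mu_\af$ (see \cite{ELMV2}). If $k$ is totally real, the packet consists of periodic orbits of the diagonal group.

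\begin{cor}\label{cor-packets}
Assume one of the following.
\begin{enumerate}
\item The degree $n\ge4$ is even, and the normal closure of $k$ has Galois group $A_n$.
\item The field $k$ is primitive, and the Dedekind zeta function of its normal closure satisfies the Riemann hypothesis.
\end{enumerate}
Then $(\ref{T3})$ holds for $\mu=\mu_\af$ and every bounded Lipschitz function $f$ on $X_n$. The constants depend only on $n$ and $f$. In particular, $\mu_\af$ tends to the Haar probability measure as $|\disc\cO|\to\infty$.
\end{cor}

\begin{proof}
Take $\bG=\PGL_n$, $\gf_\Z=M_n(\Z)/\Z$ and $K=\PGL_n(\hat\Z)$. Then $K\backslash X=X_n$, and $\Pi f$ is the mean of $f$. A basis of $\af$ defines a torus $\bT$ as in \ref{ex-adj}, and an element $g\in\PGL_n(\R)$. The measure $\mu_\af$ is the image of $\nu=g\mu_\bT$. Since $\tf\cap\gf_\Z=\cO/\Z$, we have $\disc(\nu)\asymp|\disc\cO|^{1/2}$. In both cases $k$ is primitive, so $D(\nu)=\disc(\nu)$. By Theorem \ref{thm-packets} it suffices to show $R_\nu\ll\ell^3$. In case (2) this is part of that theorem.

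In case (1) let $p$ be unramified in $k$. An $n$-cycle is an odd permutation, so the Frobenius element at $p$ preserves a proper non-empty set of embeddings of $k$. The characteristic function of this set is a minuscule cocharacter of $\bT$ defined over $\Q_p$. It is also generic, because $A_n$ acts irreducibly on the rational character space of $\bT$. Hence all but $O(\ell)$ primes are good, and $R_\nu\ll\ell^2$.
\end{proof}

\end{document}
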